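\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\real}{\mathbb{R}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\mfa}{\mathfrak{A}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bP}{\boldsymbol{P}}
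\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\res}{\restriction}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\pho}{\mathrm{ph}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Localization of Wigner particles without a mass gap\\ and the Compton scattering matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study irreducible positive energy representations of a Haag-Kastler net which contain massive Wigner particles of finite multiplicity. The mass hyperboloid may be embedded in continuous spectrum. The spectral weight which local operations create near this hyperboloid always tends to zero. We show that if it does so at least like an inverse power of some iterated logarithm, then the representation is localized in every spacelike cone. Hypercone localization, so far an assumption, follows in future and in past lightcones. Consequently both wave operators of Compton scattering, and the scattering matrix, exist in one and the same representation. The proof rests on a continuity bound for the loss of Holevo information along a chain of channels, which is uniform in the length of the chain.
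\end{abstract}

\section{Introduction}

A scattering matrix compares incoming and outgoing states in a single representation of the observables. For photons in the vacuum sector both kinds of states were constructed by Buchholz \cite{Bu77}. In a charged sector there is no vacuum vector to start from. The known constructions \cite{Bu82,AD17} therefore assume that the representation agrees with the vacuum in the regions through which the photons travel. In massive theories no such assumption is needed: Buchholz and Fredenhagen \cite{BF82} proved that a representation with an isolated mass hyperboloid is localized in spacelike cones. Their proof uses the gap above the hyperboloid, and photons close this gap.

For theories with photons, Buchholz and Roberts \cite{BR14} proposed to postulate localization in hypercones, which are certain subsets of a future lightcone. Alazzawi and Dybalski \cite{AD17} combined this postulate with the assumption that the massive particle has a sharp mass. They constructed the outgoing wave operator $W^{\out}$ for one massive particle and any number of photons. They also argued that the incoming wave operator should be missing, since hypercone localization leaves room for wild radiation in the past. The same view is taken in \cite{MRS22} and in the review \cite{DD23}, where the incoming states are drawn from a second representation.

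In this paper we show that a sharp mass, subject to a very weak regularity condition, forces localization in the future and in the past. The localization postulate can then be dropped, and the incoming wave operator exists.

\medskip
\noindent\textbf{Results.} Let $\mfa$ be the algebra of a Haag-Kastler net in a vacuum representation $\iota$. Let $\pi$ be an irreducible, Poincar\'e covariant, positive energy representation with spectral measure $E$. We assume that $\pi$ contains Wigner particles of mass $m>0$ and finite multiplicity, and we write $E_1$ for the projection on their states. To tie $\pi$ to the given vacuum, we require that each local observable tends weakly to its vacuum expectation value along some lightlike or spacelike ray. This is weaker than hypercone localization.

Our regularity condition concerns the quantity
\begin{equation}\label{intro-eps}
\eps(\de):=\big\|E(\{0<|p^2-m^2|\leq\de\})\,B\,\chi(P)E_1\big\|_{\HS},
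\end{equation}
where $B$ is one suitable almost local operator and $\chi(P)$ is an energy cut-off. Under the above assumptions $\eps(\de)\to0$ as $\de\to0$. We ask that
\begin{equation}\label{regularity}
\sum_{n}\eps(1/t_n)^{1/4}<\infty,\qquad\text{where } t_0:=1,\quad t_{n+1}:=\exp t_n .
\end{equation}
This holds as soon as
\[
\eps(\de)\leq C\big(\log\log\cdots\log(1/\de)\big)^{-\gamma}
\]
for small $\de$, with some $\gamma>0$ and any fixed number of logarithms. For comparison, the Herbst condition used in Haag-Ruelle theory for embedded masses \cite{He71,Dy05} requires an analogous spectral weight to decay like a power of $\de$. (See \cite{Du17} for a condition of another type.)

Our main result, Theorem~\ref{main}, states that
\begin{equation}\label{intro-loc}
\pi\res\mfa(\cS_\cc)\simeq\iota\res\mfa(\cS_\cc)
\end{equation}
for every spacelike cone $\cS$. Here $\cS_\cc$ is the causal complement and $\simeq$ denotes unitary equivalence. It follows that $\pi$ is hypercone localized in all future and all past lightcones. If the vacuum sector contains photons, we obtain in Theorem~\ref{Compton} two isometric, Poincar\'e covariant wave operators
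\[
W^{\out},\,W^{\inc}:\ \Gamma(\mfh_{\pho})\otimes\mfh\to\hat\hil
\]
and the scattering matrix $S=(W^{\out})^*W^{\inc}$. Here $\Gamma(\mfh_\pho)$ is the photon Fock space, $\mfh$ is the space of the massive particle and $\hat\hil$ is the Hilbert space of $\pi$.

\medskip
\noindent\textbf{Outline of the proof of (\ref{intro-loc}).} We take over the strategy of \cite{BF82}. The particle is moved to infinity inside the cone, and one has to show that its state on $\mfa(\cS_\cc)$ converges in norm. A particle of almost sharp velocity is almost invariant under translations along its worldline. Its velocity can be changed by local operations, which a distant observer does not notice. Since four velocities span $\real^4$, the state seen from distance $r$ is almost invariant under all translations of size $r$. With a mass gap the errors decay rapidly and can be summed over the scales $r=2^n$. Without a gap this summation needs much more than (\ref{regularity}).

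We therefore sum entropies instead of norms. Let $\rho$ be the state of the particle and $\nu$ a far translate of it, both restricted to $\mfa(\cS_\cc)$. Their Holevo information decreases when both states are moved further away and smeared out. We split each such step into four steps along the four velocities. For a particle of the $j$-th velocity, the steps of type $j$ lose almost no information. The key point is Lemma~\ref{chain}: the total loss over a chain of steps is uniformly continuous in the states, \emph{however many steps there are}. So the error made in changing the velocity is paid once, and not at each scale. Lemma~\ref{chain} is proved by the method of Alicki, Fannes and Winter \cite{AF04,Wi16}, which was applied to the Holevo quantity by Shirokov \cite{Sh17}.

The number of steps is limited only by the spreading of wave packets. This takes us from distance $r$ to distance $\exp(r^{1/13})$ in one stroke, and explains the tower in (\ref{regularity}).

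\medskip
\noindent\textbf{Discussion.} One would like to have (\ref{intro-loc}) with no condition on the rate of decay of $\eps$. We have not been able to prove or to disprove this. Without any rate we obtain only the comparison over exponentially long ranges in Proposition~\ref{long-range}. We also assume irreducibility and finite multiplicity, which \cite{AD17} does not. The outgoing wave operator of \cite{AD17} thus remains available in some cases which we do not cover.

Our result also bears on the physical picture behind \cite{BR14,AD17}. There, background radiation is supposed to blur the electric flux at spacelike infinity and so to evade the infraparticle theorem of \cite{Bu86}. By Corollary~\ref{flux}, this does not happen under our assumptions: in every state of $\pi$ the distant flux has asymptotically the same distribution as in the vacuum. The Gauss law is not among our axioms, but together with it this suggests that the particles covered here are electrically neutral, like atoms which carry baryon number.

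\medskip
\noindent\textbf{Summary.} Section~\ref{framework} lists the assumptions. Section~\ref{prelim} introduces the regularity condition and proves the entropy bound. Section~\ref{averaged} shows that a state close to four transported states is almost invariant. Section~\ref{sharp} constructs such states from single-particle vectors. Localization is proved in Section~\ref{localization} and applied to Compton scattering in Section~\ref{scattering}. A geometric fact is deferred to the appendix.

\section{Framework}\label{framework}

\subsection{Haag-Kastler nets}

Our setting is that of \cite[Section 2]{AD17}. We are given a net $\mco\mapsto\mfa(\mco)\subset B(\hil)$ of von Neumann algebras over the double cones of Minkowski space. It is isotonous, local, and covariant under a positive energy representation $U$ of the covering of the Poincar\'e group. It acts irreducibly and has a unique vacuum vector $\Omega$, with state $\om_0$. We write $\mfa_\loc$ for the union of the local algebras, $\mfa$ for its norm closure and $\iota$ for the defining representation. For a region $\mathcal U$, the $C^*$-algebra generated by all $\mfa(\mco)$, $\mco\subset\mathcal U$, is denoted $\mfa(\mathcal U)$. The set of points spacelike to $\mathcal U$ is $\mathcal U_\cc$, and $\mco_r$ is the standard double cone of radius $r$.

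A \emph{spacelike cone} is a set $\cS=a+\bigcup_{\lambda>0}\lambda\mco$, where the closure of the double cone $\mco$ is spacelike to the origin. It is open and convex.

\subsection{Representations}

Let $\pi$ be a representation of $\mfa$ on $\hat\hil$ which is covariant under a positive energy representation $\hat U$. The algebras $\hat\mfa(\mco):=\pi(\mfa(\mco))''$ form a net $\hat\mfa$. We write $\hat U(x)=e^{iP\cdot x}$ and $P=(P^0,\bP)$, and let $E$ be the spectral measure of $P$. Translates of operators are denoted $X(x)=\alpha_x(X)$ in either representation. Throughout we assume:
\begin{itemize}
\item[(A1)] $\pi$ is irreducible.
\item[(A2)] For some $m>0$ the projection $E_1:=E(\mathsf H_m)$ on the hyperboloid $\mathsf H_m=\{p^2=m^2,\ p^0>0\}$ is non-zero, and $\mfh:=E_1\hat\hil$ carries a finite sum of irreducible representations. Thus $\mfh\cong L^2(\real^3;\mathbb C^d)$, with $\bP$ acting by multiplication.
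\item[(A3)] There is a vector $y\neq0$ with $y^2\leq0$ such that $\pi(A(sy))\to\om_0(A)1$ weakly as $s\to\infty$, for all $A\in\mfa_\loc$.
\end{itemize}
By covariance, (A3) then holds for every Lorentz transform of $y$.

Let $V$ be a future lightcone. A \emph{hypercone} $\cC$ is the causal completion in $V$ of a hyperbolic cone on a hyperboloid in $V$ (see the appendix), and $\cC^\cc$ is its causal complement in $V$. Following \cite{AD17}, we call $\pi$ \emph{hypercone localized} if $\pi\res\mfa(\cC^\cc)\simeq\iota\res\mfa(\cC^\cc)$ for all $V$ and $\cC$. We do not assume this.

\begin{remark}
Hypercone localization implies (A3) with a future lightlike $y$. Indeed, by \cite[Lemma 6.1]{AD17} the regions $\mco+sy$ lie in a single $\cC^\cc$ for large $s$. So it suffices to check (A3) in the vacuum. There $U(sy)\to|\Omega\ran\lan\Omega|$ weakly. Moreover, $A(sy)$ commutes for large $s$ with any given local operator from the future tangent of $\mco$, and such operators create a dense set of vectors from $\Omega$.
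\end{remark}

\section{Preliminaries}\label{prelim}

\subsection{Probes and regularity}

We consider operators
\[
B=A(g):=\int d^4x\,g(x)A(x),\qquad Q=\chi(P)E_1 .
\]
Here $A=A^*\in\hat\mfa_\loc$ and $\chi\in C_0^\infty(\real^4)$ is real. The function $g$ is real and of Schwartz class, and its Fourier transform is compactly supported in $\{p^2<0\}$. Then $B$ is self-adjoint and almost local: it is approximated in norm by elements of $\hat\mfa(\mco_r)$ faster than any inverse power of $r$. Its energy-momentum transfer is compact and does not meet the closed future lightcone. For such operators, Buchholz's lemma \cite[Lemma 2.2]{Bu90} (see also \cite[Lemma 3.3]{AD17}) gives
\begin{equation}\label{Buchholz}
\int d^3x\,\|BQ\,\hat U(\bx)\Phi\|^2\leq C\|\Phi\|^2,\qquad\Phi\in\hat\hil .
\end{equation}

\begin{definition}
The pair $(B,Q)$ is a \emph{probe} if $b:=QBQ$ has a simple non-zero eigenvalue. For a probe and $0<\de\leq1$ we set
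\[
Z_\de:=E(\{0<|p^2-m^2|\leq\de\})BQ,\qquad\eps(\de):=\|Z_\de\|_\HS .
\]
We say that the particle is \emph{regular} if (\ref{regularity}) holds for at least one probe.
\end{definition}

The next lemma shows that the rate of decay is the only content of this condition.

\begin{lemma}\label{probes}
The operators $BQ$ are Hilbert-Schmidt. Probes exist, and $\eps(\de)\to0$ as $\de\to0$ for each of them.
\end{lemma}

\begin{proof}
Choose a ball $K\subset\real^3$ with $1_K(\bP)Q=Q$. Let $\Phi_i\in\mfh$ be the function $1_K$ times the $i$-th basis vector of $\mathbb C^d$. By the Plancherel theorem,
\[
\sum_i\int d^3x\,|\hat U(\bx)\Phi_i\ran\lan\hat U(\bx)\Phi_i|=(2\pi)^3\,1_K(\bP)E_1 .
\]
So (\ref{Buchholz}) gives $\|BQ\|_\HS<\infty$. The projections in the definition of $Z_\de$ tend strongly to zero, hence $\eps(\de)\to0$.

Now take unit vectors $\Psi_1,\Psi_2\in\mfh$ with disjoint compact supports $\Delta_1,\Delta_2\subset\mathsf H_m$, and put $T:=|\Psi_1\ran\lan\Psi_2|+|\Psi_2\ran\lan\Psi_1|$. The set $\Delta_1-\Delta_2$ is compact and spacelike. We can therefore choose $g$ and $\chi$ such that $T(g)=T=QTQ$. By (A1) and the Kaplansky density theorem, $T$ is the weak limit of a bounded net of self-adjoint $A_i\in\hat\mfa_\loc$. Then $QA_i(g)Q\to T$ weakly in the Banach space of compact operators. By Mazur's theorem some convex combination is within $1/4$ of $T$ in norm. As $T$ has spectrum $\{-1,0,1\}$ and the eigenvalue $1$ is simple, this combination has a simple eigenvalue in $[3/4,5/4]$.
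\end{proof}

\subsection{Loss of information along a chain}

Let $\cM$ be a von Neumann algebra. In this subsection states are normal, and a \emph{channel} is a normal unital completely positive map $T:\cM\to\cM$. We abbreviate $\rho\circ T$ by $\rho T$. We write $T\preceq T'$ if $T'=T\circ T''$ for some channel $T''$.

An \emph{ensemble} $\cE=(p_i,\rho_i)$ is a finite family of states with probabilities. Its Holevo information is
\[
I(\cE):=\sum_ip_i\,\mathrm{Ent}\Big(\rho_i\,\Big\|\,\sum_jp_j\rho_j\Big),
\]
where $\mathrm{Ent}$ is Araki's relative entropy. For two states with equal weights we write $I(\rho,\nu)$. We use four standard facts \cite[Chapter 5]{OP}.
\begin{itemize}
\item[(I1)] $0\leq I(\cE)\leq-\sum_ip_i\log p_i$.
\item[(I2)] $I(\cE T)\leq I(\cE)$ for each channel $T$.
\item[(I3)] (Donald's identity.) Divide $\cE$ into groups. Then $I(\cE)$ is the information of the ensemble of barycentres of the groups, plus the weighted mean of the informations of the groups.
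\item[(I4)] (Pinsker's inequality.) $\|\rho-\nu\|^2\leq8\,I(\rho,\nu)$.
\end{itemize}

\begin{lemma}\label{chain}
Let $T_1\preceq T_1'\preceq T_2\preceq\cdots\preceq T_L\preceq T_L'$ be channels and set
\[
D(\cE):=\sum_{l=1}^L\big(I(\cE T_l)-I(\cE T_l')\big).
\]
If $\|\rho-\rho'\|\leq\eta$ and $\|\nu-\nu'\|\leq\eta$, then
\[
|D(\rho,\nu)-D(\rho',\nu')|\leq C\sqrt\eta,\qquad|I(\rho,\nu)-I(\rho',\nu')|\leq C\sqrt\eta ,
\]
with a universal constant $C$. In particular, $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
By (I2) the numbers $I(\cE),I(\cE T_1),I(\cE T_1'),I(\cE T_2),\dots$ decrease. Hence $0\leq D(\cE)\leq I(\cE)$, so $D$ satisfies (I1). It also satisfies (I3), which is a linear identity valid for each term. Only these two properties are used below, so the argument applies to $I$ as well.

Put $\lambda:=\eta/(2+\eta)$. The positive and negative parts of $(1-\lambda)(\rho-\rho')$ have equal norms, at most $\lambda$. Adding a common positive functional to both parts, we find states $\tau,\tau'$ such that
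\[
\bar\rho:=(1-\lambda)\rho+\lambda\tau=(1-\lambda)\rho'+\lambda\tau'.
\]
In the same way $\bar\nu:=(1-\lambda)\nu+\lambda\xi=(1-\lambda)\nu'+\lambda\xi'$.

Let $\cE$ consist of $\rho,\nu$ with weights $(1-\lambda)/2$ and $\tau,\xi$ with weights $\lambda/2$. We apply (I3) to the groups $\{\rho,\tau\},\{\nu,\xi\}$, and then to the groups $\{\rho,\nu\},\{\tau,\xi\}$. This gives
\[
D(\bar\rho,\bar\nu)+\theta_1=D(\cE)=\theta_2+(1-\lambda)D(\rho,\nu)+\lambda D(\tau,\xi).
\]
By (I1), both $\theta_1$ and $\theta_2$ lie between $0$ and $-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)\leq2\sqrt\lambda$. Therefore
\[
|D(\bar\rho,\bar\nu)-D(\rho,\nu)|\leq2\sqrt\lambda+\lambda\log2 .
\]
The same bound holds with $\rho',\nu'$ in place of $\rho,\nu$, and the claim follows.
\end{proof}

\section{Almost invariant states}\label{averaged}

In this section $\cT\subset\real^4$ is an open convex cone with apex $0$, and $\cM\subset B(\hat\hil)$ is a von Neumann algebra with $\alpha_x(\cM)\subset\cM$ for $x\in\cT$. For a normal functional $\rho$ on $\cM$ and a finite measure $\mu$ with compact support in $\cT\cup\{0\}$ we set
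\[
\rho\mu:=\int d\mu(x)\,\rho\circ\alpha_x,\qquad\text{so that}\quad(\rho\mu)\mu'=\rho(\mu*\mu').
\]
Functions are identified with measures, and $\|\pa f\|_1:=\sum_\mu\|\pa_\mu f\|_1$. A probability measure $\mu$ defines a channel. We write $\mu\preceq\mu'$ if $\mu'=\mu*\kappa$ for a probability measure $\kappa$ supported in $\cT$. The corresponding channels are then ordered in the same way.

We fix a probability density $\varphi\in C_0^\infty(\cT)$ and put $\varphi_r(x):=r^{-4}\varphi(x/r)$.

\begin{proposition}\label{four}
Let $(v_1,\dots,v_4)$ belong to a fixed compact set of bases of $\real^4$. Let $\rho,\rho_1,\dots,\rho_4$ be normal states on $\cM$, and let $\eta,\si>0$ be such that for $j=1,\dots,4$:
\begin{itemize}
\item[(a)] $\|\rho-\rho_j\|\leq\eta$,
\item[(b)] $\|\rho_j(v_j\cdot\pa f)\|\leq\si\|\pa f\|_1$ for all $f\in C_0^\infty(\cT)$.
\end{itemize}
Then, for $0<r\leq r'$,
\begin{equation}\label{four-bound}
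\|\rho\varphi_r-\rho\varphi_{r'}\|\leq C\Big(\eta^{1/4}+\si^{1/4}\big(1+\log(r'/r)\big)^{1/2}\Big).
\end{equation}
The constant depends only on $\cT$, $\varphi$ and the compact set.
\end{proposition}

\begin{proof}
We may assume $\eta,\si\leq1$.

\smallskip
\noindent\emph{Step 1. A single scale.} By (a) and (b), and since the $v_j$ form a basis, we have $\|\rho(\pa_\mu f)\|\leq C(\eta+\si)\|\pa f\|_1$. Integrating along the segment from $0$ to $x\in\cT$, we get
\[
\|\rho(f*\de_x)-\rho f\|\leq C(\eta+\si)\,|x|\,\|\pa f\|_1 .
\]
Say that a probability density $f\in C_0^\infty(\cT)$ has \emph{scale} $s$ if it is supported in $|x|\leq Cs$ and $\|\pa f\|_1\leq C/s$. If $f$ and $f'$ have the same scale, we compare both with $f*f'$ and obtain
\begin{equation}\label{single}
\|\rho f-\rho f'\|\leq C(\eta+\si).
\end{equation}

\smallskip
\noindent\emph{Step 2. The chain.} Choose $w\in\cT$ and $a>0$ such that the closed Euclidean ball of radius $2a$ about $w$ lies in $\cT$. Let $\mathsf B$ be the concentric ball of radius $a$, and write $w=\sum_jc_jv_j$. Choose $\theta>0$, $L$ and an integer $N\geq2$, uniformly on the compact set of bases, such that
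\[
\theta\sum_j|v_j|\leq a,\qquad\sum_j(|c_j|+\theta)|v_j|\leq L,\qquad N\geq2L/a .
\]
Put $r_n:=2^{n/N}r$. Let $u$ be a random variable with a fixed smooth density supported in $[-1,1]$, and let $\kappa_n^j$ be the law of $r_n(c_j+\theta u)v_j$. Then $\kappa_n:=\kappa_n^1*\cdots*\kappa_n^4$ is a density of scale $r_n$, supported in $r_n\mathsf B$. We define $\mu_{-N}:=\de_0$ and
\[
\mu_{n+1}:=\mu_n*\kappa_n\quad(n\geq-N),\qquad\mu_n^j:=\mu_n*\kappa_n^1*\cdots*\kappa_n^j\quad(n\geq0).
\]
Thus $\mu_n^0=\mu_n$ and $\mu_n^4=\mu_{n+1}$. For $n\geq0$ the density $\mu_n$ has scale $r_n$.

The individual measures $\kappa_n^j$ need not be supported in $\cT$, so the $\mu_n^j$ need not increase with $j$. However, each of the two products
\[
\kappa_{n-N}*\cdots*\kappa_{n-1},\qquad\kappa_{n+1}*\cdots*\kappa_{n+N-1}
\]
is supported in $s\mathsf B$ for some $s\geq Nr_n/2\geq Lr_n/a$. Its support therefore stays in $\cT$ under any translation of length at most $Lr_n$. It follows that
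\begin{equation}\label{sandwich}
\mu_{n-N}\preceq\mu_n^j\preceq\mu_{n+N},\qquad n\geq0,\quad j=0,\dots,4 .
\end{equation}

Let $M\geq0$ be the least integer with $r_M\geq r'$, and put $\nu:=\rho\mu_M$ and $\nu_j:=\rho_j\mu_M$. Then $\|\nu-\nu_j\|\leq\eta$. By the preceding observation, $\mu_n^{j-1}*\de_{\tau v_j}$ is supported in $\cT$ for $|\tau|\leq r_n(|c_j|+\theta)$. Also $\|\pa\mu_n^{j-1}\|_1\leq C/r_n$. Both statements persist after convolution with $\mu_M$. Integrating (b) over $\tau$, we obtain
\begin{equation}\label{transport-step}
\|\rho_j\mu_n^j-\rho_j\mu_n^{j-1}\|\leq C\si,\qquad\|\nu_j\mu_n^j-\nu_j\mu_n^{j-1}\|\leq C\si .
\end{equation}

\smallskip
\noindent\emph{Step 3. Summing the losses.} For states $\rho',\nu'$ and $j=0,\dots,4$ we set
\[
\Sigma_j(\rho',\nu'):=\sum_{n=0}^{M-1}\Big(I(\rho'\mu_{n-N},\nu'\mu_{n-N})-I(\rho'\mu_n^j,\nu'\mu_n^j)\Big).
\]
Split this sum according to the residue of $n$ modulo $2N$. By (\ref{sandwich}), each of the $2N$ parts has the form treated in Lemma~\ref{chain}. Hence
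\[
|\Sigma_i(\rho,\nu)-\Sigma_i(\rho_j,\nu_j)|\leq C\sqrt\eta\qquad\text{for all } i,j,
\]
with $C$ independent of $M$. On the other hand, (\ref{transport-step}) and the continuity of $I$ give
\[
|\Sigma_j(\rho_j,\nu_j)-\Sigma_{j-1}(\rho_j,\nu_j)|\leq CM\sqrt\si .
\]
Consequently $|\Sigma_j(\rho,\nu)-\Sigma_{j-1}(\rho,\nu)|\leq C(\sqrt\eta+M\sqrt\si)$ for $j=1,\dots,4$. We add these four bounds and note that $\Sigma_4-\Sigma_0$ is a telescoping sum:
\[
I(\rho\mu_0,\nu\mu_0)-I(\rho\mu_M,\nu\mu_M)=(\Sigma_4-\Sigma_0)(\rho,\nu)\leq C(\sqrt\eta+M\sqrt\si).
\]

The densities $\mu_M$ and $\mu_M*\mu_M$ both have scale $r'$. So (\ref{single}) and Lemma~\ref{chain} give $I(\rho\mu_M,\nu\mu_M)\leq C\sqrt{\eta+\si}$. By (I4),
\[
\|\rho\mu_0-\rho(\mu_M*\mu_0)\|^2\leq C\big(\sqrt\eta+(M+1)\sqrt\si\big).
\]
Finally, $\mu_0$ has scale $r$ and $\mu_M*\mu_0$ has scale $r'$. By (\ref{single}) we may replace them by $\varphi_r$ and $\varphi_{r'}$. Since $M\leq C(1+\log(r'/r))$, this proves (\ref{four-bound}).
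\end{proof}

\section{Single-particle states of almost sharp velocity}\label{sharp}

We now fix a spacelike cone $\cS$ with apex $0$ and specialize to
\[
\cM:=\pi(\mfa(\cS_\cc))'',\qquad\cT:=-\cS .
\]
For $x\in\cT$ we have $\cS\subset\cS+x$, and so $\alpha_x(\cM)\subset\cM$. We write $\om_\Phi$ for the functional $\lan\Phi,\,\cdot\,\Phi\ran$ on $\cM$. For $\bk\in\real^3$ we let $k\in\mathsf H_m$ be the point with spatial part $\bk$.

\subsection{Transport}

\begin{lemma}\label{transport}
Let $\Phi\in\mfh$ be a unit vector with momentum support in $|\bp-\bk|\leq\si$. Then $\|\om_\Phi(k\cdot\pa f)\|\leq\si\|\pa f\|_1$ for all $f\in C_0^\infty(\cT)$.
\end{lemma}

\begin{proof}
Let $X\in\cM$. Since $P^2\Phi=m^2\Phi$, the current $\lan P_\mu\Phi,X(x)\Phi\ran+\lan\Phi,X(x)P_\mu\Phi\ran$ is conserved. Thus
\[
2k\cdot\pa\,\lan\Phi,X(x)\Phi\ran=-\pa^\mu\big(\lan(P-k)_\mu\Phi,X(x)\Phi\ran+\lan\Phi,X(x)(P-k)_\mu\Phi\ran\big).
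\]
We integrate against $f$ and use $\|(P-k)_\mu\Phi\|\leq\si$.
\end{proof}

\subsection{Comparison at large distances}

We fix a probe $(B,Q)$ and a unit eigenvector $\Psi$ of $b=QBQ$ for a simple eigenvalue $\beta\neq0$. This vector lies in $\mfh$ and has bounded energy. From now on constants may depend on the probe, on $\cS$ and on $\varphi$.

\begin{proposition}\label{compare}
There are a compact set of bases of $\real^4$ and constants $C,\si_0>0$ with the following property. For $0<\si\leq\si_0$, $0<\de\leq1$ and $R\geq1$ one can find a basis $(k_1,\dots,k_4)$ in this set, with $k_j\in\mathsf H_m$, and unit vectors $\Phi_j\in\mfh$ with momentum support in $|\bp-\bk_j|\leq\si$, such that
\begin{equation}\label{compare-bound}
\|\om_{\Phi_j}\varphi_R-\om_\Psi\varphi_R\|\leq C\eta,\qquad\eta:=\eps(\de)+\frac{\si^{-5/2}}{\de R}.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=Y^*\in\cM$ with $\|Y\|\leq1$. We put
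\[
X:=\int d^4x\,\varphi_R(x)Y(x),\qquad X_{\bx}:=\hat U(-\bx)X\hat U(\bx),\qquad Z:=Z_\de .
\]
The symbol $\approx$ denotes equality up to an error of norm at most $C(1+|\bx|)/(\de R)$.

\smallskip
\noindent\emph{Step 1. The commutator with $b$.} The first and second derivatives of $x\mapsto X(x)$ are bounded in norm by $C/R$. Hence $X_{\bx}\approx X$ and $[\chi(P),X_{\bx}]\approx0$. Moreover,
\[
(P^2-m^2)X_{\bx}Q=\big([P^\mu,[P_\mu,X_{\bx}]]+2[P^\mu,X_{\bx}]P_\mu\big)Q
\]
has norm at most $C/R$. Therefore $E(\{|p^2-m^2|>\de\})X_{\bx}Q\approx0$.

There is $c>0$ such that $\mco_{cR}\subset\cS+x$ for all $x\in\mathrm{supp}\,\varphi_R$. So $X$ commutes with $\hat\mfa(\mco_{cR})$. It follows that $[X_{\bx},B]\approx0$: for $|\bx|\leq cR/2$ we use the almost locality of $B$, and otherwise the trivial bound.

Set $\hat X_{\bx}:=E_1X_{\bx}E_1$. The above estimates give
\[
\hat X_{\bx}b\approx QX_{\bx}E_1BQ\approx QX_{\bx}BQ-QX_{\bx}Z .
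\]
Subtracting the adjoint, we find
\begin{equation}\label{commutator}
[\hat X_{\bx},b]\approx Z^*X_{\bx}Q-QX_{\bx}Z .
\end{equation}

Since $b$ is compact, the eigenvalue $\beta$ is isolated. Let $\Pi:=|\Psi\ran\lan\Psi|$ and let $G$ be the reduced resolvent, so that $G(\beta-b)=1-\Pi$. Then $\beta G=1+bG'$ with the bounded operator $G':=G-\beta^{-1}\Pi$. From $[\hat X_{\bx},b]\Psi=(\beta-b)\hat X_{\bx}\Psi$ and (\ref{commutator}) we obtain
\begin{equation}\label{eigen}
\hat X_{\bx}\Psi\approx\lan\Psi,X\Psi\ran\Psi+\beta^{-1}(1+bG')\big(Z^*X_{\bx}Q-QX_{\bx}Z\big)\Psi .
\end{equation}

\smallskip
\noindent\emph{Step 2. Narrow wave packets.} Let $\gamma\in C_0^\infty(\real^3)$ be real, supported in the unit ball, with $\int\gamma^2=1$. For $\si\leq1$ we define
\[
\gamma_{\bk}:=\si^{-3/2}\gamma\big((\bP-\bk)/\si\big)=\int d^3x\,\check\gamma_{\bk}(\bx)\hat U(\bx),\qquad\Psi_{\bk}:=\gamma_{\bk}\Psi .
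\]
Then
\begin{equation}\label{packets}
\int d^3k\,\gamma_{\bk}^2=1,\qquad\|\check\gamma_{\bk}\|_2\leq1,\qquad\int d^3x\,(1+|\bx|)|\check\gamma_{\bk}(\bx)|\leq C\si^{-5/2}.
\end{equation}
With $\Psi_{\bk,\bx}:=\hat U(-\bx)\Psi_{\bk}$ we have
\[
\lan\Psi_{\bk},X\Psi_{\bk}\ran=\int d^3x\,\check\gamma_{\bk}(\bx)\lan\Psi_{\bk,\bx},\hat X_{\bx}\Psi\ran .
\]
We insert (\ref{eigen}). The first term yields $\|\Psi_{\bk}\|^2\lan\Psi,X\Psi\ran$. The error in (\ref{eigen}) contributes at most $C\|\Psi_{\bk}\|\si^{-5/2}/(\de R)$. Three terms remain.

The term containing $bG'$ is bounded by
\[
C\|Z\|\int d^3x\,|\check\gamma_{\bk}(\bx)|\,\|b\Psi_{\bk,\bx}\|\leq C\eps(\de)\|\Psi_{\bk}\|,
\]
by the Cauchy-Schwarz inequality and (\ref{Buchholz}). In the term with $QX_{\bx}Z$ the integral can be carried out:
\[
\Big|\int d^3x\,\check\gamma_{\bk}(\bx)\lan\Psi_{\bk,\bx},QX_{\bx}Z\Psi\ran\Big|=|\lan\Psi_{\bk},QX\gamma_{\bk}Z\Psi\ran|\leq C\|\Psi_{\bk}\|\,\|\gamma_{\bk}Z\Psi\| .
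\]
For the term with $Z^*X_{\bx}Q$ we note that $\Psi=\beta^{-1}b\Psi$. Together with (\ref{Buchholz}) this gives
\[
\varrho:=\int d^3x\,|\hat U(\bx)\Psi\ran\lan\hat U(\bx)\Psi|\leq C .
\]
This term is therefore bounded by
\[
C\Big(\int d^3x\,\|Z\Psi_{\bk,\bx}\|^2\Big)^{1/2}=C\big(\mathrm{Tr}\,Z\gamma_{\bk}\varrho\gamma_{\bk}Z^*\big)^{1/2}\leq C\|Z\gamma_{\bk}\|_\HS .
\]

None of these bounds depends on $Y$. The norm of a Hermitian functional is determined on self-adjoint elements, so we conclude that
\begin{equation}\label{dk}
\big\|\om_{\Psi_{\bk}}\varphi_R-\|\Psi_{\bk}\|^2\om_\Psi\varphi_R\big\|\leq d_{\bk}:=C\Big(\|Z\gamma_{\bk}\|_\HS+\|\Psi_{\bk}\|\big(\|\gamma_{\bk}Z\Psi\|+\eta\big)\Big).
\end{equation}

\smallskip
\noindent\emph{Step 3. Choice of the momenta.} The momentum distribution of $\Psi$ is absolutely continuous. Its support in $\mathsf H_m$ is thus not contained in a hyperplane, and so it contains four linearly independent points. Choose closed balls $K_j\subset\real^3$ about their spatial parts, so small that $(k_1,\dots,k_4)$ is a basis whenever $\bk_j\in K_j$. These bases form the required compact set.

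Let $\si_0\leq1$ be at most half of the smallest radius. For $\si\leq\si_0$ we have $\int_{K_j}d^3k\,\|\Psi_{\bk}\|^2\geq c'>0$, uniformly in $\si$. On the other hand, the first relation in (\ref{packets}) and the Cauchy-Schwarz inequality give $\int_{K_j}d^3k\,d_{\bk}\leq C\eta$. Hence there is $\bk_j\in K_j$ with $\Psi_{\bk_j}\neq0$ and $d_{\bk_j}\leq C\eta\|\Psi_{\bk_j}\|^2$. We set $\Phi_j:=\Psi_{\bk_j}/\|\Psi_{\bk_j}\|$, and (\ref{dk}) gives (\ref{compare-bound}).
\end{proof}

\section{Localization in spacelike cones}\label{localization}

We keep the notation of Section~\ref{sharp}. The first result holds for every probe, without any assumption on the decay of $\eps$.

\begin{proposition}\label{long-range}
For all sufficiently large $t$, and for $r=t^{13}\leq r'\leq e^{13t}$,
\[
\|\om_\Psi\varphi_r-\om_\Psi\varphi_{r'}\|\leq C\big(\eps(1/t)^{1/4}+t^{-1/4}\big).
\]
\end{proposition}

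\begin{proof}
We apply Proposition~\ref{compare} with $\de=t^{-1}$, $\si=t^{-4}$ and $R=t^{12}$, so that $\eta=\eps(1/t)+t^{-1}$. Put $\rho:=\om_\Psi\varphi_R$, $\rho_j:=\om_{\Phi_j}\varphi_R$ and $v_j:=k_j$. Assumption (a) of Proposition~\ref{four} holds with $C\eta$. Assumption (b) follows from Lemma~\ref{transport}, since $\|\pa(\varphi_R*f)\|_1\leq\|\pa f\|_1$. Thus
\[
\|\rho\varphi_r-\rho\varphi_{r'}\|\leq C\big(\eta^{1/4}+t^{-1}(1+13t)^{1/2}\big).
\]
It remains to note that $\|\varphi_R*\varphi_s-\varphi_s\|_1\leq CR/s\leq C/t$ for $s\geq r$.
\end{proof}

\begin{theorem}\label{main}
Let $\pi$ satisfy \textup{(A1)--(A3)} and suppose that the particle is regular. Then for every spacelike cone $\cS$ there is a unitary $W_\cS:\hil\to\hat\hil$ such that
\[
\pi(A)=W_\cS AW_\cS^*,\qquad A\in\mfa(\cS_\cc).
\]
\end{theorem}

\begin{proof}
By covariance we may place the apex of $\cS$ at the origin. The statement becomes stronger when $\cS$ is made smaller. So we may also assume that $\cS_\cc$ contains a wedge $\mathcal W$ whose edge passes through the origin.

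We choose a probe satisfying (\ref{regularity}) and put $s_n:=t_n^{13}$. Then $s_{n+1}=e^{13t_n}$. By Proposition~\ref{long-range} the states $\om_\Psi\varphi_{s_n}$ converge in norm, and their limit $\om_\infty$ is a normal state on $\cM$. Since $\|\varphi_s*\de_x-\varphi_s\|_1\to0$ as $s\to\infty$, we have for every $x\in\real^4$
\begin{equation}\label{invariance}
\om_\infty(X(x))=\om_\infty(X)\qquad\text{whenever } X,\,X(x)\in\cM .
\end{equation}

\emph{The limit is the vacuum.} The closure of $\mathcal W$ contains a Lorentz transform of the vector $y$ from (A3), which we denote again by $y$. Let $A\in\mfa_\loc\cap\mfa(\cS_\cc)$, and choose $a$ such that $A(a)$ is localized in $\mathcal W$. Then so is $A(a+sy)$ for all $s\geq0$. By (\ref{invariance}), (A3) and normality,
\[
\om_\infty(\pi(A))=\lim_{s\to\infty}\om_\infty\big(\pi(A(a+sy))\big)=\om_0(A).
\]
These operators are norm dense in $\mfa(\cS_\cc)$, so $\om_\infty\circ\pi=\om_0$ on this algebra.

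\emph{The limit is faithful.} Let $q\in\cM$ be the support of $\om_\infty$. For $x\in\cT$, the projection $\alpha_x(1-q)\in\cM$ is annihilated by $\om_\infty$, by (\ref{invariance}). Hence $q\,\hat U(x)(1-q)=0$ on the open set $\cT$. By positivity of energy, the matrix elements of $\hat U(x)$ are boundary values of functions analytic in the future tube. The relation therefore holds for all $x$, and $q$ commutes with the translations. By locality $q$ also commutes with $\hat\mfa(\cS)$. Every double cone can be translated into $\cS$, so $q$ commutes with $\pi(\mfa)$. By (A1), $q=1$.

\emph{Unitary equivalence.} We use the Reeh-Schlieder argument. Let $\mathcal U$ be $\cS$ or $\cS_\cc$, and let $\Phi$ be orthogonal to $\hat\mfa(\mathcal U)\Psi$. For $A\in\hat\mfa_\loc$ the function $x\mapsto\lan\Phi,A(x)\Psi\ran$ vanishes on an open set. As $\Psi$ has bounded energy, this function extends analytically to the future tube, and so it vanishes identically. Thus $\Phi=0$ by (A1). It follows that $\Psi$ is cyclic and separating for $\cM$. In the same way $\Omega$ is cyclic for $\mfa(\cS_\cc)$.

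By the uniqueness of the standard form \cite[Chapter IX]{Ta}, the faithful normal state $\om_\infty$ is given by a vector $\hat\Omega\in\hat\hil$ which is cyclic for $\cM$. This vector is then cyclic for $\pi(\mfa(\cS_\cc))$. So $\pi\res\mfa(\cS_\cc)$ and $\iota\res\mfa(\cS_\cc)$ are both GNS representations of the restriction of $\om_0$, and $W_\cS A\Omega:=\pi(A)\hat\Omega$ defines the required unitary.
\end{proof}

\section{The Compton scattering matrix}\label{scattering}

In this section $\pi$ is as in Theorem~\ref{main}. Suppose that the vacuum sector contains massless Wigner particles. We denote their space by $\mfh_\pho$, the projection on it by $P_\pho$, and the creation operators on the symmetric Fock space $\Gamma(\mfh_\pho)$ by $a^*$.

We use the approximating sequences of \cite[Section 4]{AD17}. Let $\mfa^{C_*}$ be the linear span of the operators $\int d^4x\,A'(x)(n\cdot\pa)^5g(x)$. Here $A'\in\mfa_\loc$ is norm smooth under translations, $g\in C_0^\infty(\real^4)$, and $n$ is a future timelike unit vector. For $A\in\mfa^{C_*}$, $\hat A:=\pi(A)$ and $t\geq1$ we set
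\[
\hat A_s:=-2s\int d\om(\bn)\,(\pa_0\hat A)(s,s\bn),\qquad\bar A_{\pm t}:=\int ds\,t^{-\bar\eps}h\big(t^{-\bar\eps}(s-t)\big)\hat A_{\pm s}.
\]
In these formulas $d\om$ is the normalized measure on the unit sphere, $h$ is a smooth probability density supported in $[-1,1]$, and $0<\bar\eps<1$. Let $\mathcal D$ be the intersection of the domains of all powers of $P^0$.

\begin{theorem}\label{Compton}
The representation $\pi$ is hypercone localized, and the same holds with past lightcones in place of future ones. Moreover, for $\ex\in\{\out,\inc\}$:
\begin{itemize}
\item[(a)] The strong limits $\hat A^\out:=\lim_{t\to\infty}\bar A_t$ and $\hat A^\inc:=\lim_{t\to\infty}\bar A_{-t}$ exist on $\mathcal D$. Each $\hat A^\ex$ is a sum of creation and annihilation parts $\hat A^{\ex\pm}$, which leave $\mathcal D$ invariant.
\item[(b)] There is a unique isometry $W^\ex:\Gamma(\mfh_\pho)\otimes\mfh\to\hat\hil$ such that
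\[
W^\ex\big(a^*(P_\pho A_1\Omega)\cdots a^*(P_\pho A_n\Omega)\Omega\otimes\Phi\big)=\hat A_1^{\ex+}\cdots\hat A_n^{\ex+}\Phi
\]
for $A_i\in\mfa^{C_*}$ and $\Phi\in\mfh\cap\mathcal D$.
\item[(c)] $W^\ex$ intertwines the representation $\Gamma(U\res\mfh_\pho)\otimes(\hat U\res\mfh)$ with $\hat U$.
\end{itemize}
Consequently, the scattering matrix $S:=(W^\out)^*W^\inc$ is a Poincar\'e invariant contraction on $\Gamma(\mfh_\pho)\otimes\mfh$.
\end{theorem}

\begin{proof}
By Lemma~\ref{geometric}, each region $\cC^\cc$ lies in the causal complement of a spacelike cone. So $\pi$ is hypercone localized by Theorem~\ref{main}. For every hypercone localized representation with massive Wigner particles, the outgoing statements (a)--(c) are proved in \cite[Propositions 4.4 and 6.3, Remark 4.5, Theorem 6.7]{AD17}.

For the incoming statements, choose antiunitary operators $J$ on $\hil$ and $\hat J$ on $\hat\hil$, and define
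\begin{align*}
\mfa^\theta(\mco)&:=J\mfa(-\mco)J^{-1},&U^\theta(x,\Lambda)&:=JU(-x,\Lambda)J^{-1},\\
\pi^\theta(JAJ^{-1})&:=\hat J\pi(A)\hat J^{-1},&\hat U^\theta(x,\Lambda)&:=\hat J\hat U(-x,\Lambda)\hat J^{-1}.
\end{align*}
This is again a net in a vacuum representation, together with a covariant positive energy representation, and the particle masses are unchanged. The family of spacelike cones is invariant under $x\mapsto-x$. So $\pi^\theta$ is localized in all spacelike cones, and hence hypercone localized by Lemma~\ref{geometric}. This is the claim about past lightcones.

The class $\mfa^{C_*}$ of the new net is $J\mfa^{C_*}J^{-1}$, and the outgoing approximating sequence of $JAJ^{-1}$ is $\hat J\bar A_{-t}\hat J^{-1}$. The conjugation preserves the energy transfer, so it maps creation parts to creation parts. We apply the outgoing statements to $\pi^\theta$ and undo the conjugations. This gives (a)--(c) for $\ex=\inc$.
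\end{proof}

We do not claim that $S$ is unitary, since inelastic channels may be open. Our last result concerns observables at spacelike infinity and does not require photons.

\begin{corollary}\label{flux}
Let $\mco$ be a double cone whose closure is spacelike to the origin. For every unit vector $\Phi\in\hat\hil$,
\[
\lim_{R\to\infty}\ \sup\big\{\,|\lan\Phi,\pi(A)\Phi\ran-\om_0(A)|\ :\ A\in\mfa(R\mco),\ \|A\|\leq1\,\big\}=0 .
\]
\end{corollary}

\begin{proof}
All regions $R\mco$ lie in $\cS_\cc$ for $\cS:=-\bigcup_{\lambda>0}\lambda\mco$. So $\lan\Phi,\pi(A)\Phi\ran=\lan\Phi',A\Phi'\ran$ with $\Phi':=W_\cS^*\Phi$. By the Kaplansky density theorem there is $F\in\mfa_\loc$ with $\|F\|\leq1$ and $F\Omega$ as close to $\Phi'$ as we wish. Then $F^*F\Omega$ is close to $\Omega$. For large $R$ the operator $F$ commutes with $\mfa(R\mco)$, and so $\lan F\Omega,AF\Omega\ran=\lan F^*F\Omega,A\Omega\ran$ is close to $\om_0(A)$, uniformly in $A$.
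\end{proof}

The corollary applies in particular to the spectral projections of any flux operator affiliated with $\mfa(R\mco)$. Its distribution in the state $\Phi$ and its distribution in the vacuum approach each other in total variation.

\appendix

\section{Hypercones and spacelike cones}

Let $V$ be the future lightcone with apex $0$, and let $\mathsf H:=\{a\in V: a^2=\bar\tau^2\}$ for some $\bar\tau>0$. The map $a\mapsto\boldsymbol a/a^0$ identifies $\mathsf H$ with the open unit ball. A hyperbolic cone $\mathsf C\subset\mathsf H$ corresponds to the intersection of this ball with a solid convex Euclidean cone whose apex lies in the ball. The associated hypercone is $\cC=\mathsf C^{\cc\cc}$, cf.\ \cite{BR14,AD17}.

\begin{lemma}\label{geometric}
For every hypercone $\cC$ there is a spacelike cone $\cS$ with $\cC^\cc\subset\cS_\cc$.
\end{lemma}

\begin{proof}
The image of $\mathsf C$ contains all points of the ball near some point of the unit sphere. For $w^2=-1$, the set $\mathsf H_w:=\{a\in\mathsf H: a\cdot w\leq0\}$ corresponds to the cap $\{\boldsymbol u:\boldsymbol u\boldsymbol w\geq w^0\}$. Hence $\mathsf H_w\subset\mathsf C$ for all $w$ in a non-empty open subset $\mathcal N$ of the hyperboloid $w^2=-1$.

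Let $x\in\cC^\cc$ and $w\in\mathcal N$. We work in a frame in which $w=(0,1,0,0)$, so that $\mathsf H_w=\{a\in\mathsf H:a^1\geq0\}$. If $x^1\geq0$, then $\bar\tau x/\sqrt{x\cdot x}$ would be a point of $\mathsf C$ which is not spacelike to $x$. Thus $x^1<0$.

Put $z:=x-x^1w\in V$ and $\ell:=\sqrt{z\cdot z}$. The point $\bar\tau z/\ell$ lies in $\mathsf H_w$ and is therefore spacelike to $x$. This means $(\ell-\bar\tau)^2<|x^1|^2$, and so $\ell<\bar\tau+|x^1|$. For $s\geq\bar\tau$ we get
\[
(x-sw)^2=\ell^2-(|x^1|+s)^2<0 .
\]
So $\cC^\cc$ is spacelike to $\{sw: s\geq\bar\tau,\ w\in\mathcal N\}$. For any $w_0\in\mathcal N$, this set contains a sufficiently narrow spacelike cone with apex $2\bar\tau w_0$ and direction $w_0$.
\end{proof}

\end{document}
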